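\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ps}{\mathbb P}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\avg}{avg}

\title{The Tate and Mumford--Tate Conjectures for all surfaces with $p_g=q=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the semisimplicity, Tate and Mumford--Tate conjectures for the middle cohomology of every surface with $p_g=q=1$ over a finitely generated extension of $\Q$. No assumption is made on the deformations of the surface. Using convolution on the Albanese variety, we place the exterior powers of the transcendental cohomology in the second cohomology of other varieties. We then apply the Tate conjecture for divisors, which we prove for all smooth projective varieties in characteristic zero by Diophantine approximation.
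\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Three conjectures describe the Galois action on the second cohomology of a surface over a finitely generated subfield of $\C$. The action should be semisimple, its invariants should be spanned by divisors, and its Zariski closure should be determined by the Hodge structure.

For surfaces of geometric genus one, the general approach to these questions has been by deformation. Following Deligne \cite{DeK3}, one uses the monodromy of a family to show that the Kuga--Satake construction respects Galois actions, and then appeals to Faltings \cite{Fa1}. This was carried out for K3 surfaces and certain other varieties by Andr\'e \cite{An1}, and by Lyons \cite{Ly} for the Catanese--Ciliberto surfaces with $p_g=q=1$ and $K^2=3$. Moonen \cite{Mo} proved all three conjectures for any variety with $h^{2,0}=1$ that lies in a smooth projective family whose $H^2$ is not isotrivial.

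This leaves out the surfaces whose periods do not move. It also requires knowledge of the moduli space, and surfaces of general type with $p_g=q=1$ have not been classified. We give an argument that uses the Albanese map in place of a family.

Let $X$ be a surface with $p_g=q\in\{1,2\}$ whose Albanese map $a:X\to\Alb(X)$ is surjective; for $q=1$ surjectivity is automatic. Let $T\subseteq H^2(X_\C,\Q)(1)$ be the orthogonal complement of the divisor classes and of the classes pulled back by $a$. It is a Hodge structure of weight zero with $h^{1,-1}=h^{-1,1}=1$. Its exterior powers therefore have the same Hodge types as a twisted $H^2$. Our first theorem accounts for this.

\medskip
\noindent\textbf{Theorem A.} \emph{Suppose that $X$ is defined over a number field. For every $j\ge1$ there are a smooth projective variety $Y$ over a finitely generated field and an embedding of Hodge structures
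\[
\textstyle\bigwedge^jT\hookrightarrow H^2(Y_\C,\Q)(1)
\]
whose $\ell$-adic realization, for each $\ell$, commutes with an open subgroup of the Galois group.}
\medskip

Our main result is deduced from it.

\medskip
\noindent\textbf{Theorem B.} \emph{Let $X$ be any smooth projective surface with $p_g=q=1$ over a finitely generated subfield $k_0$ of $\C$. For a prime $\ell$, let $r_\ell$ be the representation of $\Gal(\bar k_0/k_0)$ on $H^2(X_{\bar k_0},\Q_\ell)(1)$. Then:
\begin{itemize}
\item[(i)] $r_\ell$ is semisimple.
\item[(ii)] (Tate Conjecture) The Tate classes are spanned by divisor classes.
\item[(iii)] (Mumford--Tate Conjecture) The identity component of the Zariski closure of the image of $r_\ell$ is the Mumford--Tate group of $H^2(X_\C,\Q)(1)$, extended to $\Q_\ell$.
\end{itemize}
For a surface over a number field with $p_g=q=2$ and surjective Albanese map, (i) and (ii) hold, and (iii) holds for $T$.}
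\medskip

For earlier results on particular families with $p_g=q=2$, see \cite{CP}.

We have no control over the varieties $Y$, which may have large $h^{2,0}$. To use Theorem A we therefore need the Tate conjecture for divisors in general.

\medskip
\noindent\textbf{Theorem C.} \emph{For every smooth projective variety $Y$ over a finitely generated subfield $k_0$ of $\C$ and every prime $\ell$, the Tate classes in $H^2(Y_{\bar k_0},\Q_\ell)(1)$ are spanned by divisor classes.}
\medskip

The proof of Theorem C begins as in the work of Artin and Swinnerton-Dyer \cite{ASD} over finite fields: a Tate class that is not algebraic yields torsors of unbounded order under an abelian scheme over an open subset of $\ps^1$. By Dirichlet's principle, some of these torsors are very close, as complex manifolds, to having a section. This makes a certain Wronskian small. A zero estimate shows that the Wronskian vanishes nowhere, and Zhang's inequality on heights \cite{Zh} gives a contradiction. Interpolation determinants and zero estimates are standard tools of transcendence theory, in the forms given by Laurent and Philippon. A Diophantine approach to cycle conjectures in codimension one was advocated by Bost \cite{Bo}.

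Theorem A rests on the Tannakian formalism of Kr\"amer and Weissauer \cite{KW}. That Galois groups and Hodge structures normalize the resulting Tannaka groups is an idea taken from Lawrence--Sawin \cite{LS} and Kr\"amer--Lehn--Maculan \cite{KLM}. The final step uses the classifications of Zarhin \cite{Za} and Moonen \cite[\S2]{Mo}.

We do not show that the embeddings in Theorem A are given by algebraic cycles. For surfaces with $p_g=1$ and $q=0$ whose periods do not move, our method gives only statement (ii).

In \S2 we attach torsors to a Tate class, and in \S3 we prove Theorem C. Theorem A is proved in \S4, which is independent of \S\S2--3. In \S5 we deduce Theorem B from two axioms.

\medskip
\noindent\textbf{Conventions and notations.}
The letter $K$ denotes a number field inside $\C$, which we replace by finite extensions when necessary. A \emph{Tate class} is a class fixed by an open subgroup of the Galois group. Sums over the places $v$ of a number field $K'$ are weighted by $[K'_v:\Q_v]/[K':\Q]$.

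We use the following remark several times. Let $V\subseteq H^2(Y_\C,\Q)(1)$ be a sub-Hodge structure with $V_\ell=V\otimes\Q_\ell$ stable under Galois. If Theorem C holds for $Y$, then the Tate classes in $V_\ell$ are spanned by the Hodge classes in $V$, since $V_\ell\cap\NS_{\Q_\ell}=(V\cap\NS_\Q)\otimes\Q_\ell$.

\section{Preliminaries on torsors}

\subsection{}
It suffices to prove Theorem C for surfaces over number fields. Indeed, $H^2(Y)$ injects into the $H^2$ of a surface section. Moreover, a surface over a finitely generated field has a specialization to a number field with the same Picard number \cite[Thm.\ 5.2]{An2}, and Tate classes specialize to Tate classes.

In \S\S2--3, let $X$ be an arbitrary smooth projective surface over $K$. We assume, aiming at a contradiction, that there is a nonzero Galois-invariant class
\[
\bar\alpha\in H^2(X_{\bar K},\Q_\ell)(1)
\]
orthogonal to all divisors. These properties survive pullback to an alteration. By \cite[Thm.\ 8.2]{dJ} we may thus assume that $X$ has a regular projective model $\mathcal X$ over $O_K$.

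Let $S$ be a finite set of places containing those above $\ell$ and those of bad reduction. The Leray spectral sequence degenerates with $\Q_\ell$-coefficients, so a multiple of $\bar\alpha$ lifts to $\alpha_0\in H^2(\mathcal X_{O_{K,S}},\Z_\ell(1))$. Let $\Gamma$ be an integral multiple of Murre's projector $\pi_2$ \cite{Mu}. It acts by a nonzero scalar on $H^2$ and sends zero-cycles into the Albanese kernel, up to torsion. Put $\alpha=\Gamma^*\alpha_0$.

In what follows, $N$ ranges over the powers of $\ell$.

\begin{lem}\label{flat}
For each finite place $v$, the restriction of $\alpha$ to $X_{K_v}$ comes from $\varprojlim_N H^2_{\mathrm{fppf}}(\mathcal X_{O_v},\mu_N)$.
\end{lem}

\begin{proof}
We first show that $\alpha$ pairs to zero in $H^2(K_v,\Z_\ell(1))=\Z_\ell$ with every zero-cycle. It is enough to show that $\alpha_0$ pairs to zero with any $z$ in the Albanese kernel. For this we may enlarge $K_v$, and assume that $z$ is a divisor of degree zero on a smooth ample curve $C$ with a rational point.

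The class $\alpha_0|_C$ has degree zero, so it defines $c\in H^1(K_v,V_\ell J_C)$. Up to sign, the pairing in question is the local Tate pairing of $c$ with the Kummer class of $z$. A multiple of $z$ lies in $\ker(J_C\to\Alb X)^0$. Hence only the image $\bar c$ of $c$ in $H^1(K_v,V_\ell(J_C/\Pic^0X))$ matters.

If $v\nmid\ell$, this group is zero. If $v\mid\ell$, the extension classified by $\bar c$ is a subrepresentation of the relative cohomology $H^2(X_{\bar K_v},C_{\bar K_v};\Q_\ell)(1)$, so it is de Rham. For an abelian variety, the de Rham classes are spanned by Kummer classes \cite[Ex.\ 3.11]{BK}. These are orthogonal to the Kummer classes of the dual abelian variety, so the pairing vanishes.

By Saito--Sato \cite[Thm.\ 1.1.3]{SS}, a Brauer class on $X_{K_v}$ that vanishes on all zero-cycles extends to $\mathcal X_{O_v}$; their purity hypothesis holds in dimension three. By regularity, $\Br(\mathcal X_{O_v})\to\Br(X_{K_v})$ is injective, and $\Pic(\mathcal X_{O_v})\to\Pic(X_{K_v})$ is surjective with finitely generated kernel. The Kummer sequence shows that $\alpha\bmod N$ has a finite nonempty set of lifts. These can therefore be chosen compatibly.
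\end{proof}

The conclusion persists when $K$ is enlarged, and we shall not use the regularity of $\mathcal X$ again. We take $K$ totally imaginary.

\subsection{}
Choose a Lefschetz pencil $\tilde X\to\ps^1$ of high degree with a rational base point. Let $t$ be the coordinate on $\ps^1$, let $\Sigma$ consist of $\infty$ and the critical values, and put $U=\ps^1\setminus\Sigma$. Let $J\to U$ be the relative Jacobian and let $A=J/\Pic^0(X)$, of relative dimension $g>0$. The monodromy of $A$ is Zariski-dense in the symplectic group \cite[5.10]{DeW}, so its generic fiber is geometrically simple.

Since $\alpha$ has degree zero on the fibers, the Leray spectral sequence gives compatible classes in $H^1(U,J[N])$. Let $\beta_N\in H^1(U,A[N])$ be their images. After enlarging $S$, all of them extend to one model of $U$ over $O_{K,S}$.

For an integer $u\ge1$, let $Y_{N,u}\to U$ be the $A[N]$-torsor with class $u\beta_N$. Put
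\[
P=P_{N,u}=Y_{N,u}\times^{A[N]}A,\qquad f:P\to A,\quad f(y,x)=Nx .
\]
Then $P$ is a torsor under $A$, and $f$ is finite \'etale of degree $N^{2g}$.

Over $\C$, the class $\alpha$ vanishes on a neighborhood of each fiber, because it has degree zero on every component. Let $\Lambda$ be the local system of period lattices of $A$, and let $\iota:U\hookrightarrow\ps^1$ be the inclusion. It follows that
\begin{equation}\label{parabolic}
\beta=(\beta_N)_N\in H^1(\ps^1(\C),\iota_*\Lambda)\otimes\Z_\ell .
\end{equation}

\begin{lem}\label{order}
The order of $P_{N,1}$ in $H^1(\C(t),A)$ tends to infinity with $N$.
\end{lem}

\begin{proof}
The orders are nondecreasing; suppose they are bounded. The map $J\to A\times\Alb(X)$ is an isogeny. The component of our class in the constant factor is zero, by the analogue of \eqref{parabolic} and the simple connectedness of $\ps^1$. So a fixed integer kills the image of $\alpha\bmod N$ in $H^1(\C(t),J)$ for every $N$. By Tsen's theorem this group is the Brauer group of the generic fiber, and it contains $\Br(\tilde X_\C)$. The Kummer sequence then gives $\bar\alpha\in\NS\otimes\Q_\ell$, a contradiction.
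\end{proof}

\begin{lem}\label{kummer}
Let $t_0\in U(K)$ and let $v$ be a finite place. There are a closed $v$-adic disc about $t_0$ and finitely many analytic sections $\sigma_i$ of $A$ over it with the following property. For all $(N,u)$, there is an isomorphism of torsors $P\simeq A$ over the disc under which
\[
f(x)=Nx+\textstyle\sum n_i\sigma_i,\qquad 0\le n_i<N .
\]
\end{lem}

\begin{proof}
Write $t-t_0=\varpi^e\tau$, where $\varpi$ is a uniformizer, and put $R=O_v[[\tau]]$. The curve over $t_0$ defines an $O_v$-point of the Hilbert scheme of $\mathcal X$. For large $e$, the pencil over $R[1/\varpi]$ therefore extends to a flat projective curve $\mathcal C\subseteq\mathcal X_R$.

Every Azumaya algebra on $\mathcal C$ splits. Indeed, it splits on the closed fiber, which is a proper curve over a finite field. A splitting module lifts to all thickenings because $H^2(\mathcal O)=0$, and the formal lift algebraizes. So Lemma \ref{flat} shows that the pullback of $\alpha$ comes from $\varprojlim\Pic(\mathcal C)/N$.

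By the existence theorem of formal geometry, $\Pic(\mathcal C)$ is the product of a profinite group and a finitely generated free group. Hence $\Pic(\mathcal C)\otimes\Z_\ell$ surjects onto this inverse limit. Thus $\alpha=\sum\lambda_ic_1(\mathcal M_i)$ over $R[1/\varpi]$, a finite sum with $\lambda_i\in\Z_\ell$. As $\sum\lambda_i\deg\mathcal M_i=0$, we may twist by the base point to make each $\mathcal M_i$ of degree zero.

Let $\sigma_i$ be the corresponding sections of $A$. Then $Y_{N,u}$ is the torsor of $N$-division points of an integral combination of the $\sigma_i$, whose coefficients matter only modulo $N$. This gives the lemma.
\end{proof}

\subsection{}
Fix a symmetric, rigidified, relatively very ample line bundle $L$ on $A$. At each place, give it the fiberwise canonical metric. Tate's limiting construction shows that this differs from the metric of a projective embedding by a factor that is bounded over closed discs in $U$. At archimedean places the factor and its inverse grow at most polynomially near $\Sigma$.

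Put $M=f^*L$. A local section of $Y_{N,u}$ identifies $P$ with $A$ and $f$ with $[N]$. It therefore identifies $M$ isometrically with $L^{N^2}$.

\begin{lem}\label{charts}
Fix $t_0\in U(K)$ and a $K$-basis of the invariant one-forms on $A_{t_0}$. There are constants $c_v\ge1$, independent of $(N,u)$ and almost all equal to $1$, with the following property. Each $x\in P_{t_0}(\bar K_v)$ is the center of an open polydisc of radius $c_v^{-1}$ in $P$, with coordinates $(t-t_0,z_1,\dots,z_g)$, such that
\begin{itemize}
\item the $dz_i$ restrict to the given basis on the tangent space to the fiber at $x$;
\item $M$ has a frame on the polydisc whose norm lies between $c_v^{-N^2}$ and $c_v^{N^2}$.
\end{itemize}
\end{lem}

\begin{proof}
For $v$ outside a fixed finite set, all the data extend over $O_v[[t-t_0]]$, where $Y_{N,u}$ is finite \'etale. Then $P$ is smooth over this ring and the metric comes from the model. We take the residue polydisc of $x$.

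For archimedean $v$, we have $(P,M)\simeq(A,L^{N^2})$ over a fixed disc, and the claim follows by compactness.

For each remaining $v$, identify $P$ with $A$ by Lemma \ref{kummer}. By the theorem of the cube, $M$ is isometric to a product of the pullbacks of $L$ by the maps
\[
x,\qquad x+\sigma_i,\qquad\sigma_i,\qquad\sigma_i+\sigma_{i'},
\]
with exponents $O(N^2)$. These finitely many maps do not depend on $(N,u)$. By smoothness and quasi-compactness, every $x$ is the center of a polydisc of fixed radius that each of them sends into a single residue class of projective space. Each pullback then has a frame whose norm is uniformly bounded above and below.
\end{proof}

From now on $k=N^2m$, where $N$ is large and $m$ is large in terms of $(N,u)$. The letter $C$ denotes constants independent of $N$, $u$ and $m$.

\begin{lem}\label{sections}
There are linearly independent sections $s_1,\dots,s_D\in H^0(P,M^m)$, with $k^{g+1}/(4\,g!)\le D\le k^{g+1}$, such that:
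\begin{itemize}
\item[(a)] $\|s_i\|\le e^k(1+|t|)^k$ at every archimedean place;
\item[(b)] if $b_v$ is the supremum of the $\|s_i\|_v$ on the polydiscs of Lemma \ref{charts}, for finitely many given $t_0$, then $\sum_v\log^+b_v\le Ck$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $x_0,\dots,x_g\in H^0(A,L)$ algebraically independent over $K(t)$. Choose $N^{2g}$ sections $e_i$ of some $M^{m_0}$ that are linearly independent over the function field of $A$. All these sections have polynomial growth near $\Sigma$. After multiplying by polynomials in $t$, we may assume that they are bounded near $\Sigma\setminus\{\infty\}$. Take the sections
\[
t^a\,e_i\,f^*(x^I),\qquad 0\le a\le k/2,\quad |I|=m-m_0 .
\]
Their number is asymptotic to $k^{g+1}/(2\,g!)$. The bounds for the $x_i$ do not depend on $(N,u)$, and they are raised to a power at most $k/N^2$. The bounds for the $e_i$ do not depend on $m$, and they equal $1$ at almost all places. This gives (a) and (b).
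\end{proof}

Let $E$ be the $K$-vector space spanned by the $s_i$.

\section{Tate classes in degree two}

\subsection{}
We begin with the zero estimate.

\begin{lem}\label{bounded}
Let $\delta>0$. Suppose the generic fiber of $P_\C$ has an effective divisor $\Theta$, defined over $\C(t)$ and numerically equivalent to $kL$, with a geometric point of multiplicity at least $\delta k$. Then the order of $P$ in $H^1(\C(t),A)$ is bounded in terms of $A$, $L$ and $\delta$.
\end{lem}

\begin{proof}
We work on generic fibers. The multiplier ideal $\mathcal J$ of $\frac{g}{\delta k}\Theta$ is defined over $\C(t)$, and it is nontrivial at the given point. Put $b=\lceil g/\delta\rceil+g+1$. Over an algebraic closure, $\mathcal J\otimes L^b$ is globally generated, by Nadel vanishing and Castelnuovo--Mumford regularity \cite[\S\S9.3--9.4]{La}. Let $Z$ be the union of the top-dimensional components of the zero locus of $\mathcal J$. It has dimension $d<g$ and degree at most $b^g(L^g)$.

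Let $Z'\subseteq A$ be a complete intersection of $d+1$ members of $|L|$. The action map pushes $Z\times Z'$ forward to an effective divisor $\Theta'$ on $P$. Pontryagin products of powers of $L$ are positive multiples of powers of $L$. Hence $\Theta'\cdot L^{g-1}$ is $\deg Z$ times a positive constant depending only on $d$ and $(A,L)$. So $\Theta'$ is nonzero and of bounded degree. As $A$ is geometrically simple, $\Theta'$ is ample, and it defines a polarization $\lambda:A\to A^\vee$ of bounded degree.

Sending $x\in P$ to the pullback of $\mathcal O(\Theta')$ by $y\mapsto x+y$ gives a map $P\to\Pic^\lambda_A$, equivariant with respect to $\lambda$. The torsor $\Pic^{2\lambda}_A$ has a rational point, namely the pullback of the Poincar\'e bundle by $(1,\lambda)$. Therefore $2\deg\lambda$ kills $P$.
\end{proof}

\begin{prop}\label{zero}
For $0<\delta\le1$ there are integers $w_0$ and $N_0$ with the following property. Suppose $P$ has order greater than $N_0$ over $\C(t)$. Then no nonzero $s\in E_\C$ vanishes to order at least $\delta k$ at $w_0$ points of $P(\C)$ lying in distinct fibers.
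\end{prop}

\begin{proof}
Let $\mathcal A$ be the normalization of the closure of $A_\C$ in a product of a projective space with $\ps^1$, embedded by $L$. Let $\partial_1,\dots,\partial_g$ be a basis of the invariant vertical vector fields on $A$. Let $c$ be a large integer, exceeding their pole orders over $\Sigma$, and put
\[
\mathcal H=\mathcal O(1)(c\Sigma),\qquad\mathcal H_1=\mathcal H^2(c\Sigma).
\]
The bundle $\mathcal H_1$ is nef, and it is very ample on the fibers over $U$.

Let $U'$ be a component of $(Y_{N,u})_\C$, of degree $e$ over $U$. Let $\mathcal A'$ be the normalized base change of $\mathcal A$ to the completion of $U'$. Over $U'$ we have $(P,M^m)\simeq(A,L^k)$. By Lemma \ref{sections}(a) and the Riemann extension theorem, every $s\in E_\C$ extends to a section of $\mathcal H^k$ on $\mathcal A'$, provided that $c$ is large in terms of $(A,L)$.

Suppose $s\ne0$ vanishes to order at least $\delta k$ at $w$ points in distinct fibers. These lift to $we$ points in distinct smooth fibers of $\mathcal A'$, which we call marked. Choose $\xi\in H^0(\mathcal A,\mathcal H)$ nonzero at all of them. In characteristic zero derivations extend to normalizations, so for multi-indices $b$ with $|b|<\delta k/2$ we obtain sections
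\[
s_b=\xi^{2k}\,\partial^b(s/\xi^k)\in H^0(\mathcal A',\mathcal H_1^k).
\]
Each vanishes to order at least $\delta k/2$ at the marked points. Take $N_0$ from Lemma \ref{bounded}, applied to $\delta/2$. Then the $s_b$ have no common zero on the generic fiber outside $\xi=0$.

We construct effective cycles $Z_i$ of codimension $i$ whose components dominate the base and do not lie in $\xi=0$. Put $Z_0=\mathcal A'$. A general combination of the $s_b$ vanishes on no component of $Z_i$. Intersect $Z_i$ with its divisor, discard the components in $\xi=0$, and write the rest as $Z_{i+1}+V_{i+1}$, where $V_{i+1}$ is vertical. For dimension reasons $Z_{g+1}=0$.

Let $\mu$ denote the sum of the multiplicities at the marked points. Then $\mu(Z_0)=we$, and
\[
\mu(Z_{i+1})+\mu(V_{i+1})\ge\tfrac{\delta k}2\,\mu(Z_i).
\]
A vertical component contains at most one marked point, so
\[
\mu(V_{i+1})\le\deg_{\mathcal H_1}V_{i+1}\le k^{i+1}e\,(\mathcal H_1^{g+1})_{\mathcal A}.
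\]
Together these give $w\le(g+1)(2/\delta)^{g+1}(\mathcal H_1^{g+1})_{\mathcal A}$. Any larger integer serves as $w_0$.
\end{proof}

\subsection{}
We now fix the parameters. Let $\mathcal N$ be a vector bundle on $\ps^1_\C$ extending $\Lie A$, whose local sections are bounded for the Hermitian norm $|\cdot|$ defined by $L$. Any algebraic extension has this property after twisting down along $\Sigma$. Choose $n$ so that $\mathcal N(n)$ is globally generated with vanishing $H^1$, and so that
\begin{equation}\label{nchoice}
6^{g+1}n^{-g}\le\tfrac18 .
\end{equation}
Apply Proposition \ref{zero} with $\delta=1/n$. Fix $w\ge\max(n,w_0)$ and distinct points $t_1,\dots,t_w\in U(K)$. The constants below may depend on these choices, but not on the small number $\varepsilon>0$ that we now introduce.

Using \eqref{parabolic}, write $\beta=\sum\lambda_i\gamma_i$ with $\lambda_i\in\Z_\ell$ and $\gamma_i\in H^1(\ps^1(\C),\iota_*\Lambda)$. By Dirichlet's principle, for every $N$ there is a $u\ge1$, bounded in terms of $\varepsilon$ alone, such that
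\[
u\lambda_i\equiv a_i\pmod N,\qquad |a_i|\le\varepsilon N .
\]
By Lemma \ref{order}, $P=P_{N,u}$ has order greater than $N_0$ when $N$ is large. We fix such a $P$.

Take a fixed finite cover of $\ps^1(\C)$ by discs $U_\kappa$, each containing at most one point of $\Sigma\cup\{t_i\}$, with each such point in the closure of only one disc. Represent the $\gamma_i$ by \v Cech cocycles on this cover. Then $Y_{N,u}$ has sections $y_\kappa$ over $U_\kappa\cap U$ with
\[
y_{\kappa'}-y_\kappa=\exp(c_{\kappa\kappa'}),\qquad c=\textstyle\sum(a_i/N)\gamma_i=O(\varepsilon).
\]
Here we regard flat sections of $\Lambda\otimes\mathbb R$ as holomorphic sections of $\Lie A$.

Put $Q=P_{t_1}\times\dots\times P_{t_w}$, and let $o\in Q(\C)$ have components $y_\kappa(t_i)$. Give each factor the flat metric defined by $L$. For $p=(p_i)\in Q(\C)$, set
\[
r(p)=\min\bigl(1,\ \max(\varepsilon,\ \max_i\operatorname{dist}(p_i,o_i))\bigr).
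\]
Near $o_i$ we use the chart $(t,z)\mapsto y_\kappa(t)+\exp z$. There $M^m\simeq L^k$, which we trivialize by the $k$th power of a fixed frame.

\begin{lem}\label{schwarz}
There is a constant $r_1>0$ with the following property. Let $r=r(p)\le r_1$, and let $s\in H^0(P_\C,M^m)$ satisfy $\|s\|\le(1+|t|)^k$. Suppose $s$ vanishes to order at least $6k/n$ at $p_1,\dots,p_n$. Then at each of $p_1,\dots,p_w$, its Taylor coefficients of order less than $k/n$ are at most $C^kr^{k/n}$.
\end{lem}

\begin{proof}
Put $\mathcal N'=\mathcal N(t_1+\dots+t_n)$. Since $H^1(\mathcal N')=0$, we can write $c_{\kappa\kappa'}=\eta_\kappa-\eta_{\kappa'}$ with sections $\eta_\kappa$ of $\mathcal N'$ of size $O(\varepsilon)$. We may add to all the $\eta_\kappa$ any one global section of size $O(r)$. The sections $y_\kappa+\exp\eta_\kappa$ glue to a holomorphic section $\nu$ of $P$ over $U\setminus\{t_1,\dots,t_n\}$.

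Fix a small $r_0>0$. As $\mathcal N'$ is globally generated, the sections $\nu$ so obtained pass through every point of our charts with
\begin{equation}\label{tube}
|t-t_i|=r_0,\qquad|z|\le Cr\qquad(1\le i\le w).
\end{equation}

Let $\Omega\subseteq\ps^1(\C)$ be the complement of the discs $|t-t_i|<\sqrt r$ for $i\le n$. On $\Omega$ we have $|\eta_\kappa|^2\le Cr$. Consider
\[
\varphi=\log\|s\circ\nu\|+\frac k2\log(1+|t|^2)-\frac{2k}n\sum_{i\le n}\log|t-t_i| .
\]
This is bounded above on $\Omega\setminus\Sigma$. Let $\varphi^*$ be its supremum, which we may assume is not $-\infty$.

In terms of a local period matrix $\tau$ and coordinates $z=x+iy$, the norm of a section of $L^k$ is $|\theta|\exp(-\pi k\,{}^ty(\operatorname{Im}\tau)^{-1}y)$ with $\theta$ holomorphic. Also
\[
|z|^2={}^tx(\operatorname{Im}\tau)^{-1}x+{}^ty(\operatorname{Im}\tau)^{-1}y .
\]
The first summand is a convex function of $(x,\operatorname{Im}\tau)$, hence plurisubharmonic. So $\log\|s\circ\nu\|+\pi k|\eta_\kappa|^2$ is subharmonic.

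Consequently, on each $U_\kappa\cap\Omega$, the function $\varphi$ is within $Crk$ of a function whose Laplacian for the spherical metric is at least a fixed positive multiple of $k$. Being bounded above, that function extends across $\Sigma$ with the same property. The mean value inequality on discs of fixed radius gives
\[
\varphi\le\varphi^*-c'k+Crk
\]
outside the discs $|t-t_i|<r_0$, $i\le n$, for a constant $c'>0$. For small $r_1$, the maximum principle on the remaining annuli then gives $\varphi^*\le\max_{\partial\Omega}\varphi+Crk$.

On the circle $|t-t_i|=\sqrt r$, the point $\nu(t)$ is within $C\sqrt r$ of $p_i$. There $\|s\circ\nu\|\le C^kr^{3k/n}$ by the Schwarz lemma. Hence
\[
\varphi^*\le\frac{2k}n\log r+Ck .
\]
So $|s|\le C^kr^{2k/n}$ on the sets \eqref{tube}. By the maximum principle the same bound holds for $|t-t_i|\le r_0$. Cauchy's inequalities finish the proof.
\end{proof}

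\subsection{}
For $p\in Q(\bar K)$, expand the elements of $E\otimes\bar K$ at the points $p_i$, in formal coordinates normalized as in Lemma \ref{charts}. Order the monomials $(t-t_i)^az^b$ first by total degree, then by $i$, then by $a$, and finally lexicographically in $b$.

A change of such coordinates replaces $z$ by $z+c\,(t-t_i)$ plus terms of higher order. Hence the least monomial occurring in a section is independent of the coordinates. So is its coefficient, regarded as an element of the fiber of $M^m$ at $p_i$.

The nonzero elements of $E\otimes\bar K$ have exactly $D$ distinct least monomials, say $D_i$ of them at $p_i$. By Proposition \ref{zero}, all have degree less than $k/n$. Let
\[
\Delta(p)\in\bigotimes_i\bigl(M^m|_{p_i}\bigr)^{\otimes D_i}
\]
be the determinant of the coefficients of these monomials in $s_1,\dots,s_D$. Passing to an echelon basis shows that $\Delta(p)$ is nonzero and independent of the coordinates and frames. We may therefore estimate it in a different chart at each place.

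Put $h(p)=N^{-2}\sum_i\hat h_L(f(p_i))$, a sum of nonnegative terms. Let $\vartheta=2/[K:\Q]$ be the weight of the place given by $K\subseteq\C$. Write $\avg$ for the average over the conjugates of $p$ over $K$.

\begin{prop}\label{height}
For all $p\in Q(\bar K)$,
\[
h(p)+\frac\vartheta{2n}\avg\log r(p)\ge-C .
\]
\end{prop}

\begin{proof}
The product formula gives
\[
\sum_v\log\|\Delta(p)\|_v=-m\sum_iD_i\,\hat h_L(f(p_i))\ge-kD\,h(p).
\]
By Lemmas \ref{charts} and \ref{sections} and Cauchy's inequalities, any set of places contributes at most $CkD$ to the left side.

Consider a conjugate $p'\in Q(\C)$ with $r(p')\le r_1$. Declare the $s_i$ orthonormal. The matrix defining $\Delta(p')$ has operator norm at most $C^k$. By \eqref{nchoice}, the sections vanishing to order at least $6k/n$ at $p'_1,\dots,p'_n$ form a subspace of $E_\C$ of dimension at least $D/2$. On this subspace the operator norm is at most $C^kr(p')^{k/n}$, by Lemma \ref{schwarz}. Therefore
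\[
\|\Delta(p')\|\le C^{kD}\,r(p')^{kD/2n}.
\]
After enlarging $C$, this holds for $r(p')>r_1$ as well. Sum over all places and divide by $kD$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The height $h$ belongs to the ample metrized $\Q$-line bundle $\mathcal L=N^{-2}(M_{t_1}\boxtimes\dots\boxtimes M_{t_w})$ on $Q$. This bundle is pulled back from a canonically metrized one on an abelian variety, so its arithmetic self-intersection is zero. Let $\omega$ be its curvature form and let $d=gw$. The flat K\"ahler manifold $(Q(\C),\omega)$ is isomorphic to $\prod A_{t_i}(\C)$ with the form defined by $L$. In particular it does not depend on $\varepsilon$.

Let $z$ be flat coordinates centered at $o$, and let $\chi$ be a fixed cutoff function with small support, equal to $1$ near $o$. Put
\[
\psi=\tfrac\eta2\,\chi\,\log(|z|^2+\varepsilon^2).
\]
We can fix $0<\eta\le1/(2n)$ so that $\omega+dd^c\psi\ge0$ for all small $\varepsilon$. We have $\eta\log r\le\psi\le0$.

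Multiply the metric of $\mathcal L$ at our complex place by $e^{-\psi}$. The new height is $h+\vartheta\avg\psi$, and by Proposition \ref{height} it is at least $-C$ at every algebraic point. By Zhang's inequality \cite[Thm.\ 1.10]{Zh}, the normalized height of a variety for a semipositive metric is at least the infimum of the heights of its points. Thus
\[
-C\le\frac{\vartheta}{(d+1)\int\omega^d}\sum_{i=0}^d\int_{Q(\C)}\psi\;\omega^{d-i}\wedge(\omega+dd^c\psi)^i .
\]
Every term on the right is nonpositive. On the ball $|z|\le\varepsilon$, the measure $(dd^c\psi)^d$ has positive mass independent of $\varepsilon$, and $\psi\le\eta\log(2\varepsilon)$. So the term $i=d$ tends to $-\infty$ as $\varepsilon\to0$. This contradiction shows that $\bar\alpha$ does not exist.
\end{proof}

\section{Exterior powers}

\subsection{}
We return to a surface $X$ over $K$ as in Theorem A, and put $B=\Alb(X)$. We regard sheaves of geometric origin on $B$ both as pure Hodge modules and as $\ell$-adic sheaves over $K$. We write $H(\mathcal W)$ for the hypercohomology $H^0(B,\mathcal W)$. A perverse sheaf is \emph{negligible} if its Euler characteristic is zero.

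By the decomposition theorem, $Ra_*\Q(1)[2]$ is a sum of shifted constant sheaves and a semisimple perverse sheaf $\mathcal P_1$ of weight zero with no constant summand. The constant summands account for the cohomology of $X$ outside degree two. So the cohomology of $\mathcal P_1$ is concentrated in degree zero.

It follows that the negligible summands of $\mathcal P_1$ have no cohomology. The summands supported on points contribute only classes of curves. Let $\mathcal P$ be the sum of the other simple summands, and put $H=H(\mathcal P)$. Then $T\subseteq H$, compatibly with Hodge structures and Galois actions. The cup product is nondegenerate on $H$, and $\dim F^1H=1$.

\begin{lem}\label{positive}
Let $\mathcal W$ be a simple polarizable complex Hodge module on $B$ that is not negligible. Suppose its support has dimension $d>0$, and let $F^p$ be the smallest nonzero step of the Hodge filtration on its generic local system. Then $F^{p+d}H(\mathcal W)\neq0$.
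\end{lem}

\begin{proof}
Let $d=1$, and let $Z$ be the normalization of the support, a curve of positive genus. Let $\mathcal F$ be the extension of $F^p$ inside the Deligne extension with residues in $(-1,0]$. Then $F^{p+1}H(\mathcal W)=H^0(Z,\omega_Z\otimes\mathcal F)$ by \cite{Zu}.

The degree of $\mathcal F$ is the integral of its curvature, which is nonnegative, minus the sum of its residues; see \cite{Pe}. If there are no sections, Riemann--Roch forces $Z$ to be elliptic and $\mathcal F$ to have degree zero. The curvature and the residues then vanish. So $F^p$ is a flat unitary summand with trivial local monodromy. By simplicity, $\mathcal W$ is a local system on an elliptic curve, and is negligible.

For $d=2$, which occurs only when $q=2$, we use \cite[\S15]{PPS}: the graded pieces of a simple Hodge module with positive Euler characteristic on an abelian variety are M-regular. A nonzero M-regular sheaf has a nonzero section. The sections of the lowest piece form $F^{p+d}H(\mathcal W)$.
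\end{proof}

\begin{lem}\label{simple}
If $\mathcal P_\C$ is not simple, then Theorem A holds for $X$.
\end{lem}

\begin{proof}
If $q=2$, each simple summand of $\mathcal P_\C$ comes from a finite local system on an open subset of $B$. By Lemma \ref{positive} each contributes to $F^1H$, so there is only one.

Let $q=1$. Then $\mathcal P$ comes from a variation $\mathbb V$ of type $\{(0,-1),(-1,0)\}$, belonging to a factor of the relative Jacobian of $a$. By Lemma \ref{positive}, at most one simple summand of $\mathbb V_\C$ has a $(0,-1)$-part. By conjugation, at most one has a $(-1,0)$-part. So if $\mathbb V_\C$ is not simple, it has two summands, each of a single Hodge type. Its monodromy is then unitary and integral, hence finite.

The factor of the Jacobian therefore becomes isogenous to a constant abelian variety $B'$ over a finite cover $Z$ of $B$. This gives $T\subseteq H^1(Z)\otimes H^1(B')(1)$, compatibly with Galois actions.

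Let $B''$ be the Kuga--Satake variety attached to the full Clifford algebra of $T$. Then $\bigwedge^jT$ embeds as a Hodge structure in $\End H^1(B'')$. Hodge classes on abelian varieties are absolute Hodge \cite{DeH}, so this embedding commutes with an open subgroup of the Galois group of a finitely generated field of definition. Take $Y=B''\times B''^\vee$.
\end{proof}

\subsection{}
Assume from now on that $\mathcal P_\C$ is simple. Convolution is defined by $\mathcal W*\mathcal W'=R(+)_*(\mathcal W\boxtimes\mathcal W')$, where $+$ is the group law of $B$.

By the K\"unneth formula, convolution products of $\mathcal P$ and its dual have cohomology only in degree zero. Each is the sum of a semisimple perverse sheaf without negligible summands and a complex without cohomology. We discard the second summand. By \cite{KW}, the summands of these products form a semisimple Tannakian category with fiber functor $H(-)$. Its group $G\subseteq\GL(H_\C)$ is reductive and acts irreducibly.

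\begin{lem}\label{normal}
Let $\Gamma$ be either the Mumford--Tate group of $H$, or the identity component of the Zariski closure of the Galois image in $\GL(H_\ell)$. Then $\Gamma$ commutes with $\End_G(H^{\otimes j})$. It also acts trivially on the determinant of every $G$-submodule of $H^{\otimes j}$, over any extension of the coefficients.
\end{lem}

\begin{proof}
The reductive group $G$ is the pointwise stabilizer of its invariants in the spaces $H^{\otimes i}\otimes(H^\vee)^{\otimes i'}$. These invariants are the cohomology of the summand supported at the origin in the corresponding convolution product. So they form rational sub-Hodge structures that are stable under Galois. Hence $G$ is defined over $\Q$ and is normalized by $\Gamma$.

Let $\mathfrak g=\Lie G$, and let $\mathfrak g'$ be the sum of $\mathfrak g$ and the scalars. An element of $\Lie\Gamma$ is $G$-invariant modulo $\mathfrak g$. By complete reducibility and Schur's lemma, it lies in $\mathfrak g'$. This proves the first assertion.

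For the same two reasons, $\mathfrak g'$ has only one $G$-invariant linear form up to scale. So the trace on any $G$-submodule is a multiple of the trace on $H$. The latter vanishes on $\Lie\Gamma$, because $\Gamma$ preserves the cup product.
\end{proof}

\begin{proof}[Proof of Theorem A]
The algebra of endomorphisms of the perverse sheaf $\mathcal P^{*j}$ carries a Hodge structure and a Galois action. It is identified with $\End_G(H^{\otimes j})$ compatibly with both. By Lemma \ref{normal}, it is of type $(0,0)$ and is fixed by an open subgroup of the Galois group. Consequently each rational summand of $\mathcal P^{*j}$ is a Hodge module, and its $\ell$-adic realization is a subsheaf defined over a finite extension of $K$.

The $G$-module $\bigwedge^jH$ is a direct sum of spaces $H(\mathcal W)$, with $\mathcal W$ a simple rational summand. It is enough to embed each of these in a twisted $H^2$, since we may take the product of the resulting varieties. Let $d$ be the dimension of the support of $\mathcal W$. Let $\mathbb V$ be its generic variation of Hodge structure, of weight $-d$, on a smooth open subset $Z^0$ of the support. The support is defined over $\bar\Q$, and $\mathbb V$ has an integral structure.

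If $d=0$, then $H(\mathcal W)$ has dimension one. By Lemma \ref{normal} it is trivial in both realizations after enlarging $K$, and we take $Y=\ps^1$.

If $d>0$, we use the fact that $F^2\bigwedge^jH=0$. By Lemma \ref{positive}, this forces $F^{2-d}\mathbb V=0$.

Let $d=1$. Then $\mathbb V$ has type $\{(0,-1),(-1,0)\}$, so $\mathbb V=R^1\pi_*\Q(1)$ for a complex abelian scheme $\pi:\mathcal B\to Z^0_\C$. Since the endomorphisms of the local system $\mathbb V$ are of type $(0,0)$, this abelian scheme is rigid \cite{Fa2}. It is therefore defined over a number field.

The space $H(\mathcal W)$ is the lowest weight part of the subspace of $H^2(\mathcal B,\Q)(1)$ on which $[2]^*$ acts by $2$. Let $Y$ be a smooth projective compactification of $\mathcal B$. The lowest weight part of $H^2(\mathcal B)$ is the quotient of $H^2(Y)$ by a space of divisor classes. This quotient splits compatibly in both realizations. So $H(\mathcal W)$ embeds in $H^2(Y,\Q)(1)$.

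Let $d=2$. Then $\mathbb V(-1)$ has type $(0,0)$, so its monodromy is finite. In this case $H(\mathcal W)$ embeds in $H^2(Y,\Q)(1)$, where $Y$ resolves the corresponding Galois cover of $B$.

In both cases it remains to compare Galois actions. The geometric local system $\mathbb V_\ell$ now has two structures over $K$: one from convolution, and one from $\mathcal B$ or the cover. After enlarging $K$, both commute with $\End(\mathbb V)$. Let $F$ be the center of this division algebra. The two structures, and hence the two actions on $H(\mathcal W)_\ell$, differ by a character
\[
\psi:\Gal(\bar K/K)\to(F\otimes\Q_\ell)^\times .
\]

Consider the determinant of an eigenspace of $F$ on $H(\mathcal W)\otimes\bar\Q_\ell$. For the first action it has finite order, by Lemma \ref{normal}. For the second action, $F$ acts through algebraic correspondences. So at each place above $\ell$, the Hodge--Tate weights of the eigenspace are given by the Hodge numbers of some eigenspace of $F$ on $H(\mathcal W)_\C$. These weights sum to zero, again by Lemma \ref{normal}. A character of $\Gal(\bar K/K)$ with all Hodge--Tate weights zero has finite order.

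Both determinants thus have finite order. As every eigenspace is nonzero, $\psi$ has finite order, and the two actions agree on an open subgroup.
\end{proof}

\section{Applications to Galois representations}

\subsection{Axioms}
Let $T\subseteq H^2(X_\C,\Q)(1)$ be cut out by an algebraic projector on a smooth projective surface $X$ over $K$. Let $\mathbf M$ be its Mumford--Tate group. Let $\mathbf G_\ell$ be the identity component of the Zariski closure of the Galois image in $\GL(T_\ell)$. We assume:
\begin{enumerate}
\item[(A1)] $h^{1,-1}(T)=1$, and $T$ contains no nonzero Hodge class.
\item[(A2)] For all $\ell$ and $j$, the groups $\mathbf G_\ell$ and $\mathbf M_{\Q_\ell}$ have the same invariants in $\bigwedge^jT_\ell$.
\end{enumerate}

\medskip
\noindent\textbf{Main Example.} The Hodge structure $T$ of the introduction satisfies (A1) by construction. It satisfies (A2) by Theorems A and C.
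\medskip

Over an algebraically closed coefficient field, call a subgroup of $\SO(T)$ \emph{standard} if it has the form
\[
\prod\SO(T_i)\times\prod\GL(W_i),\qquad\text{where}\quad T=\bigoplus T_i\oplus\bigoplus(W_i\oplus W_i^\vee)
\]
is an orthogonal decomposition with $\dim T_i\ge3$ and with $W_i$, $W_i^\vee$ isotropic. We use three known results.
\begin{itemize}
\item The group $\mathbf M$ is standard \cite{Za}.
\item If $\mathbf G_\ell$ is reductive and fixes no nonzero vector, then it is standard \cite[Thms.\ 2.4, 2.6]{Mo}. This rests on work of Pink and involves no hypothesis on deformations.
\item The rank and semisimple rank of the reductive quotient of $\mathbf G_\ell$ are independent of $\ell$. Moreover, over one finite extension of $K$ the Zariski closures of the Galois images are connected for all $\ell$. These are theorems of Serre and Hui; see \cite[Thms.\ 1.3, 1.4, 3.19]{Hu}.
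\end{itemize}

\subsection{}
\begin{thm}\label{general}
Under (A1) and (A2), $\mathbf G_\ell=\mathbf M_{\Q_\ell}$ for every $\ell$.
\end{thm}

\begin{proof}
A standard group fixes the lines $\det T_i$ pointwise. For each $i$, it also fixes the element of $\bigwedge^2T=\mathfrak{so}(T)$ that acts by $1$ on $W_i$, by $-1$ on $W_i^\vee$, and by $0$ elsewhere. Any connected subgroup of $\SO(T)$ fixing these tensors preserves all the summands, and so lies in the standard group.

By (A2), it follows that $\mathbf G_\ell\subseteq\mathbf M_{\Q_\ell}$ for all $\ell$. If $\mathbf G_\ell$ is reductive, then it is standard too, and the same argument gives equality. It remains to prove reductivity.

We do this first for one prime. Enlarge $K$ so that it is totally imaginary and Galois over $\Q$, and so that all the Zariski closures are connected. Choose a prime $\ell'$, unramified in $K$, whose Frobenius class is that of complex conjugation.

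Suppose $\mathbf G_{\ell'}$ has a nontrivial unipotent radical. The subspace of $T_{\ell'}$ that it fixes is degenerate, since otherwise the orthogonal complement would contain a further fixed vector. The kernel of the form on this subspace is a nonzero isotropic subrepresentation $W\subseteq T_{\ell'}$.

The character $\det W$ is de Rham and pure of weight zero, so it comes from an algebraic Hecke character. Its Hodge--Tate weights $n_\tau$, indexed by the embeddings $\tau:K\to\bar\Q_{\ell'}$, satisfy $n_{\tau c}=-n_\tau$ for every complex conjugation $c$. Since $\det W$ takes values in $\Q_{\ell'}^\times$, the $n_\tau$ are also invariant under $\Gal(\bar\Q_{\ell'}/\Q_{\ell'})$. By the choice of $\ell'$, they all vanish. So $\det W$ has finite order, and by connectedness it is trivial.

By (A2), $\mathbf M$ fixes the line $\det W$ pointwise, and hence preserves $W$. But an isotropic submodule of a standard group is a sum of some of the $W_i$ and $W_i^\vee$, with no dual pair among them. Its determinant is nontrivial unless it is zero. This contradiction shows that $\mathbf G_{\ell'}=\mathbf M_{\Q_{\ell'}}$.

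Now let $\ell$ be arbitrary. Comparing with $\ell'$, we see that $\mathbf G_\ell$ contains a maximal torus of $\mathbf M_{\Q_\ell}$, and that the geometric character groups of $\mathbf G_\ell$ and $\mathbf M$ have the same rank. If $\mathbf G_\ell$ were not reductive, it would lie in a proper parabolic subgroup of $\mathbf M_{\Q_\ell}$, by the Borel--Tits theorem. The character group of that parabolic has larger rank than that of $\mathbf M$. It injects into the character group of $\mathbf G_\ell$, because $\mathbf G_\ell$ contains a maximal torus. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
Statement (ii) is a case of Theorem C. Suppose that $X$ is defined over a number field. Theorem \ref{general} gives the Mumford--Tate conjecture for $T$. Since $\mathbf M$ is reductive, $T_\ell$ is semisimple.

For $q=1$, the complement of $T$ consists of divisor classes, so (i) and (iii) follow. For $q=2$, the complement is spanned by divisor classes and $H^2(\Alb X)$. The latter is semisimple by \cite{Fa1}, which gives (i).

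Finally, let $q=1$ and let $k_0$ be finitely generated. Spread $X$ out to a smooth projective family over a smooth variety defined over a number field. If its second cohomology is not isotrivial, then (i) and (iii) follow from \cite[Main Theorem]{Mo}. If it is isotrivial, it becomes constant on a finite cover of the base. The Hodge structure and the identity component of the Zariski closure of the Galois image then agree with those of a fiber over a number field, which is the case just treated.
\end{proof}

\end{document}
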